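\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\AVR}{\operatorname{AVR}}
\newcommand{\dv}{\operatorname{div}}

\title[Curvature pinching and the parity of the dimension]{Curvature pinching, Euclidean volume growth, and the parity of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study complete Riemannian $n$-manifolds of Euclidean volume growth that satisfy $Ric\geq\varepsilon\,|Rm|\,g$ for some $\varepsilon>0$. For $n=3$, this is R.~Hamilton's pinching condition, and such manifolds are known to be flat. We prove that they are flat whenever $n$ is odd, and that they are asymptotic to a free quotient of $\RR^n\setminus\{0\}$ for every $n$. We also construct a four-dimensional example with positive Ricci curvature, so the restriction on $n$ cannot be dropped. The same construction gives a nonflat complete four-manifold with $Ric\geq0$ that is flat outside a compact set.
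\end{abstract}
\maketitle

\section{Introduction}
Throughout, $(M,g)$ is a complete, connected Riemannian manifold of dimension $n\geq3$ with $Ric\geq0$. We write $R$ for its scalar curvature and $Rm$ for its curvature tensor. We say that $(M,g)$ is Ricci-pinched if
\begin{align}\label{ricci pinching}
Ric\geq\varepsilon\,R\,g
\end{align}
for some $\varepsilon>0$, and curvature-pinched if
\begin{align}\label{pinching}
Ric\geq\varepsilon\,|Rm|\,g
\end{align}
for some $\varepsilon>0$. The second condition implies the first, and the two are equivalent if $n=3$. We say that $(M,g)$ has Euclidean volume growth if
$$
\AVR=\lim_{r\to\infty}\frac{|B_r(p)|}{\omega_n\,r^n}>0,
$$
where $\omega_n$ is the volume of the Euclidean unit ball.

R.~Hamilton conjectured that a Ricci-pinched three-manifold is compact or flat. After earlier work of B.-L.~Chen and X.-P.~Zhu \cite{CZ}, this was established by Ricci flow in the papers of J.~Lott \cite{Lott}, of A.~Deruelle, F.~Schulze, and M.~Simon \cite{DSS}, and of M.-C.~Lee and P.~Topping \cite{LT}. The proof reduces the conjecture to the following statement, for which G.~Huisken and T.~Koerber \cite{HK} found a short argument using inverse mean curvature flow; see also \cite{BMOP,CXZ}.

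\begin{thm}[\cite{DSS,LT,HK}]\label{known}
A Ricci-pinched three-manifold of Euclidean volume growth is isometric to $\RR^3$.
\end{thm}

The extensions to higher dimensions known to us require more structure than \eqref{pinching}. A.~Deruelle, F.~Schulze, and M.~Simon \cite{DSS2} extended Theorem \ref{known} to PIC1-pinched manifolds. Together with M.-C.~Lee and P.~Topping \cite{DLSST}, they then removed the assumption on the volume. PIC1 pinching implies \eqref{pinching}, and these proofs depend on its good behavior under Ricci flow. For K\"ahler manifolds, Y.~Deng and R.~Ji \cite{DJ} showed that \eqref{ricci pinching} forces $(M,g)$ to be compact or Ricci-flat; see also the work of G.~Liu and L.~Ni \cite{LN}. L.~Ni has asked whether every Ricci-pinched manifold with $R>0$ is compact; see \cite{Ni}.

Condition \eqref{pinching} is the weakest one that confines $Rm$ to a closed cone whose nonzero elements have positive Ricci curvature. We show that the validity of Theorem \ref{known} under this condition depends on the dimension in an unexpected way.

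\begin{thm}\label{odd}
Let $(M,g)$ be curvature-pinched and of Euclidean volume growth. Then $(M,g)$ has a unique asymptotic cone, and this cone is $\RR^n/\Gamma$ for a finite group $\Gamma\subset O(n)$ acting freely on $S^{n-1}$. If $n$ is odd, then $(M,g)$ is isometric to $\RR^n$.
\end{thm}

\begin{thm}\label{four}
There is a complete, curvature-pinched four-manifold $(M,g)$ with $Ric>0$ and $\AVR=1/72$. Moreover, $M$ carries a complete, nonflat metric with $Ric\geq0$ that is flat outside a compact set.
\end{thm}

\begin{rema}
Theorem \ref{odd} contains Theorem \ref{known} and the odd-dimensional case of \cite[Theorem 1.3]{DSS2}. One cannot replace \eqref{pinching} by \eqref{ricci pinching} in it, as the product of the Eguchi--Hanson space with a line shows. We do not know whether nonflat examples exist in even dimensions $n\geq6$, and we make no claim about manifolds with $\AVR=0$.
\end{rema}

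\begin{rema}
By Theorem \ref{four}, the question of L.~Ni has a negative answer even if the volume growth is Euclidean and the whole curvature tensor is bounded by a multiple of $R$. The second metric shows that no rate of curvature decay forces a four-manifold with $Ric\geq0$ to be Ricci-flat. This contrasts with the gap theorems in dimension three \cite{CLL} and under nonnegative complex sectional curvature \cite{CL}.
\end{rema}

Here is an outline of the proofs. By the Bianchi identity, the tensor $S=\frac12\,R\,g-Ric$ is divergence-free. On an almost Euclidean ball, this and \eqref{ricci pinching} make $r^{2-n}\int_{B_r}R$ decay like a power of $r$ as $r\to0$. This decay replaces the two-sided Ricci bound in the regularity theory of M.~Anderson \cite{An} and of J.~Cheeger and A.~Naber \cite{CN1,CN2}. The main task is then to exclude limit spaces $\RR^k\times\RR^m/\Gamma$ with $k\geq1$ and $\Gamma\neq\{1\}$. We transport an almost affine function towards the singular set through all scales, and we use it in Bochner's formula to show that curvature cannot concentrate there. It follows that the singularity persists at arbitrarily small scales, which is absurd. Hence the asymptotic cone is smooth away from its vertex. Parity enters only at the end, through the fact that $\RR P^{n-1}$ does not bound if $n$ is odd.

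For Theorem \ref{four}, we start with the flat orbifold $\RR^3/(\mathbb{Z}_2\times\mathbb{Z}_2)$, which has three singular rays. If these rays are allowed to end at conical points, the orbifold can be changed on a compact set so that its curvature is nonnegative and somewhere positive. We apply the ansatz of G.~Gibbons and S.~Hawking \cite{GH} over this base. In the resulting circle bundle, the rays are covered by smooth exceptional fibers. We close up the bundle over the conical points by bolts modeled on those in \cite{EH,Page}, spread the positivity by a conformal change in the spirit of P.~Ehrlich \cite{Eh}, and smooth the remaining singularities.

\section{Proof of Theorem \ref{odd}}\label{section odd}
In this section, $(M,g)$ is nonflat, curvature-pinched, and of Euclidean volume growth. Decreasing $\varepsilon$, we may assume that \eqref{ricci pinching} holds as well. The positive constants $c$ and $C$ depend only on $(M,g)$. Note that $|Rm|\leq C\,R$.

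Let $\alpha=\varepsilon/4$. A chart of radius $r$ at $x\in M$ is an embedding of the Euclidean ball $\BB_r$ that maps $0$ to $x$, has harmonic coordinate functions, and satisfies
$$
\sup|g_{ab}-\delta_{ab}|+r^\alpha\,[g_{ab}]_\alpha\leq\delta_0 .
$$
The small constant $\delta_0$ is fixed in Appendix \ref{appendix}. Let $\rho(x)$ be the supremum of the radii of such charts.

A rescaling is a pointed manifold $(M,r^{-2}g,x)$. When we work with a rescaling, all quantities refer to the rescaled metric, and $B_r$ is the ball about the base point. Let $\mathcal X$ be the set of pointed Gromov--Hausdorff limits of sequences $M_i$ of rescalings. This set is compact, and it is closed under scaling and under change of base point. By \cite{CC1,CC2}, volumes converge along such sequences, and the tangent cones and asymptotic cones of members of $\mathcal X$ are metric cones. The density of a point is the volume ratio of its tangent cones. We call a point regular if its density is $1$ and singular otherwise. The following facts are proven in Appendix \ref{appendix}.

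\begin{prop}\label{regularity}
The function $\rho$ is finite and $2$-Lipschitz. Let $M_i\to X\in\mathcal X$.
\begin{enumerate}[(i)]
\item If $x_i\to x$, then $\liminf\rho(x_i)>0$ if $x$ is regular, and $\rho(x_i)\to0$ otherwise. The regular set is open, and the metrics subconverge there in $C^\alpha$ in harmonic coordinates.
\item The only cone in $\mathcal X$ that splits off $\RR^{n-2}$ is $\RR^n$.
\item For all $x\in M$, $r>0$, and compactly supported Lipschitz functions $f$,
$$
\int_{B_r(x)}R\leq C\,r^{n-2}\qquad\text{and}\qquad\int_MR\,f^2\leq C\int_M|\nabla f|^2 .
$$
\item If $X$ is a cone or splits off a line, then $\int_{B_r}R\to0$ for every $r>0$.
\item If $\int R\to0$ over compact subsets of the regular set, then the regular set is flat. Moreover, every weak limit of $S/\int_{B_1}R$ on the regular part of $B_1$ is then divergence-free.
\end{enumerate}
\end{prop}

The rest of the section is mainly devoted to the next statement.

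\begin{prop}\label{no splitting}
The only cone in $\mathcal X$ that splits off a line is $\RR^n$.
\end{prop}

Suppose that this is false. By Proposition \ref{regularity} (i), the singular cones in $\mathcal X$ that split off a line form a compact set. Let $K$ be one of them whose volume ratio $\Theta<1$ is maximal. By the equality case of the Bishop--Gromov theorem, the following holds.
\begin{equation}\label{maximality}
\parbox{0.85\textwidth}{If $Z\in\mathcal X$ has $\AVR\geq\Theta$ and some tangent cone at a singular point $z\in Z$ splits off a line, then $(Z,z)$ is isometric to that cone and has volume ratio $\Theta$.}
\end{equation}
Write $K=\RR^k\times K'$ with $k\geq1$ maximal, and call $\RR^k\times\{0\}$ the spine. It is the set of all vertices of $K$. By \eqref{maximality}, all other points are regular. By Proposition \ref{regularity} (ii), (iv), and (v),
$$
K=\RR^k\times\RR^m/\Gamma,
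$$
where $m\geq3$ and $\Gamma$ is a group of order $1/\Theta$ that acts freely on $S^{m-1}$. We use coordinates $(z,w)\in\RR^k\times\RR^m$. When we write $M_i\to K$, the base point of $K$ is the origin. Closeness of pointed spaces refers to a fixed metric for the pointed Gromov--Hausdorff topology.

\begin{lem}\label{isolated}
There is $\eta_0>0$ with the following property. If $(Z,z)\in\mathcal X$ is $\eta_0$-close to $(K,0)$, has $\AVR\geq\Theta$, and has flat regular set, then $Z$ is isometric to $K$ and $z$ lies within distance $1/2$ of the spine.
\end{lem}
\begin{proof}
We claim that $Z=\RR^n/\Gamma'$ with $|\Gamma'|\leq|\Gamma|$. If \eqref{maximality} applies to $Z$, this follows as for $K$. Otherwise, no tangent cone at a singular point of $Z$ splits off a line. Applying \eqref{maximality} to such a cone, we see that it is regular away from its vertex. It is therefore a flat cone over a spherical space form. Hence each singular point of $Z$ is isolated, and small annuli about it are flat with finite fundamental group. Their holonomy has a fixed point, so the singular point is a flat orbifold point. Thus $Z$ is a complete flat orbifold with $\AVR\geq\Theta$, and the claim follows.

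Up to conjugacy, there are finitely many such groups $\Gamma'$. Every pointed limit of rescalings of $\RR^n/\Gamma'$ is the quotient of $\RR^n$ by a subgroup of $\Gamma'$. If this limit is $K$, the subgroup has order $|\Gamma|$ and so equals $\Gamma'$. This proves the lemma.
\end{proof}

On the bundle $\RR\oplus T^*M$, with the norm $|v|+|V|$, consider the connection
$$
D(v,V)=(dv-V,\nabla V).
$$
Its parallel sections correspond to affine functions. Its curvature is bounded by $C\,R$, and parallel transport along a curve of length $l$ has norm at most $1+l$.

We will use the radial gauge. Let $U$ be a fixed convex coordinate domain on which $g$ is uniformly equivalent to the Euclidean metric. Extend an orthonormal frame at $a\in U$ by parallel transport along segments. The resulting frame $F$ is bounded with bounded inverse, and $|DF|(x)\leq C\int_0^1R(a+t\,(x-a))\,dt$. Averaging over $a$, we find a frame with
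\begin{align}\label{gauge}
\int_U|DF|\leq C\int_UR .
\end{align}
The same applies to the Levi-Civita connection.

\begin{lem}\label{section}
Let $M_i\to K$. For $i$ large, there is a Lipschitz section $\sigma=(v,V)$ over $B_8$ with $|\sigma|\leq C$ and
$$
\int_{B_8}|D\sigma|\leq C\int_{B_{50}}\rho\,R .
$$
Moreover, $|V|\to1$ in measure on $B_8\cap\{|w|>1/10\}$. The constant $C$ does not depend on the sequence.
\end{lem}
\begin{proof}
Let $\mathcal E=\int_{B_{50}}\rho\,R$. By Proposition \ref{regularity} (iv), $\mathcal E\to0$. We identify compact subsets of the regular part of $K$ with subsets of $M_i$.

\emph{Step 1: a section away from the spine.} Let $\tilde A=\{|z|\leq10,\ 10^{-3}\leq|w|\leq10\}$ and $A=\tilde A/\Gamma$. Since $m\geq3$, we can cover $\tilde A$ by finitely many small balls $U_j$ whose nerve is simply connected. Lift the metric of $M_i$ and choose frames $F_j$ over $U_j$ as in \eqref{gauge}. By the Poincar\'e inequality, the transition matrices are within $C\,\mathcal E$ in $L^1$ of constant matrices, and these satisfy the cocycle condition up to an error $C\,\mathcal E$. We multiply the $F_j$ by constant matrices so that the constants along a spanning tree of the nerve become the identity. Since the nerve is simply connected, all the others are then within $C\,\mathcal E$ of the identity. A partition of unity now gives a bounded family $F$ of $n+1$ sections over $\tilde A$ with $\int|DF|\leq C\,\mathcal E$.

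By \cite{CC1}, there are harmonic functions $z_i$ that converge to the first coordinate of $\RR^k$ and satisfy $\int_{B_{50}}|\nabla^2z_i|^2\to0$. Hence $D(z_i,dz_i)\to0$ in $L^1$. By the Poincar\'e inequality, $(z_i,dz_i)$ is within $o(1)$ in $L^1(\tilde A)$ of a linear combination of the members of $F$ with bounded constant coefficients. Averaging this combination over $\Gamma$, we obtain a bounded section $\sigma_0$ over $A$ with
\begin{align}\label{top}
\int_A|D\sigma_0|\leq C\,\mathcal E\qquad\text{and}\qquad\int_A|\sigma_0-(z_i,dz_i)|\to0 .
\end{align}

\emph{Step 2: a doubling map.} Let $N_\eta$ be the set of $x\in M$ such that, for some $r>0$ and some $q\in K$ with $|w(q)|=1$, the distance from $(M,r^{-2}g,x)$ to $(K,q)$ is less than $\eta$. For $\eta$ small, $r$ is comparable to $\rho(x)$ and is determined by $x$ up to a factor close to $1$. We call it the scale of $x$. By Proposition \ref{regularity} (i), a neighborhood of $x$ is then identified, almost isometrically at scale $r$, with a large compact piece of the regular part of $K$. By Schauder estimates in harmonic charts, we may arrange that the transition maps between these identifications are $C^2$-close to local homotheties that preserve the vector field $w\cdot\partial_w$.

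Fix $\eta_1$ small and patch these vector fields together on $N_{\eta_1}$, using a partition of unity at scale $\rho$. The result is $C^1$-close to $w\cdot\partial_w$ in each identification. For $\eta_2\ll\eta_1$, its flow for time $\log2$ defines an injective map $\Psi:N_{\eta_2}\to M$ that is locally $C^1$-close to $(z,w)\mapsto(z,2\,w)$. In particular,
\begin{align}\label{doubling}
|d\Psi|\leq2.1\qquad\text{and}\qquad|\det d\Psi|\geq2^m-1\geq7 .
\end{align}
If $x\in N_{\eta_2}$ has scale $r$, the flow line from $x$ to $\Psi(x)$ has length at most $1.1\,r$. If also $\Psi(x)\in N_{\eta_2}$, its scale is at least $1.9\,r$.

For $\eta_3\ll\eta_2$, there is a function $\chi:M\to[0,1]$ supported in $N_{\eta_2}$ with $\chi=1$ on $N_{\eta_3}$ and $|d\chi|\leq C/\rho$. We claim that, for $i$ large and all $x\in B_9\cap N_{\eta_2}\setminus N_{\eta_3}$,
\begin{align}\label{exit}
\int_{B_{\rho(x)/c}(x)\cap\{\rho\geq c\,\rho(x)\}}R\geq c\,\rho(x)^{n-2}.
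\end{align}
If no $c$ works for all sequences, we can rescale at points violating \eqref{exit} so that $\rho(x)=1$ and pass to a limit with $c\to0$. The limit has $\AVR\geq\Theta$ by the Bishop--Gromov theorem, and its regular set is flat by Proposition \ref{regularity} (v). Since we may take $\eta_2\ll\eta_0$, it equals $K$ by Lemma \ref{isolated}. Its base point is regular. Hence $x\in N_{\eta_3}$ eventually, a contradiction.

At the points $x$ in question, $\rho(x)\to0$ uniformly as $i\to\infty$. Also, $\rho$ is comparable to $\rho(x)$ on the domain of integration in \eqref{exit}. Fubini's theorem therefore gives
\begin{align}\label{cutoff}
\int_{B_9}|d\chi|\leq C\,\mathcal E .
\end{align}

\emph{Step 3: extension towards the spine.} Let $\psi$ be a function of $|w|$ with values in $[0,1]$ that vanishes for $|w|\leq0.01$ and equals $1$ for $|w|\geq0.015$. We extend it by zero near the spine. Let $\Omega_0=B_8$, $\Omega_{j+1}=\Psi(\Omega_j\cap\{(1-\psi)\,\chi>0\})$, and $\Omega=\bigcup_j\Omega_j$. The scales grow geometrically along an orbit, so $\Omega\subset B_9$. Let $P$ denote parallel transport for $D$ from $\Psi(x)$ back to $x$ along the flow line. We define $\sigma$ on $\Omega$ by
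$$
\sigma=\psi\,\sigma_0+(1-\psi)\,\chi\,P(\sigma\circ\Psi).
$$
For each $i$, this recursion terminates after a bounded number of steps, because $\rho$ has a positive lower bound on $B_9$. The flow lines along an orbit have bounded total length, so $|\sigma|\leq C$.

The formula for the variation of parallel transport bounds $|D(P(\sigma\circ\Psi))|$ by $|P|\,|d\Psi|\,|D\sigma|\circ\Psi$ plus $C$ times the integral of $R$ along the flow line. Where $d\psi\neq0$, we have $\chi=1$ and $\sigma\circ\Psi=\sigma_0\circ\Psi$. Hence the terms that contain $d\psi$ contribute at most $C\int_A|D\sigma_0|$. Using $|P|\leq1.1$, \eqref{doubling}, and the injectivity of the flow, we obtain
$$
\int_\Omega|D\sigma|\leq\frac12\int_\Omega|D\sigma|+C\int_A|D\sigma_0|+C\int_{B_9}\big(|d\chi|+\rho\,R\big).
$$
The lemma follows from \eqref{top} and \eqref{cutoff}.
\end{proof}

The next lemma says that curvature does not concentrate on the spine. It is here that $k\geq1$ is essential.

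\begin{lem}\label{no concentration}
Let $M_i\to K$. For $i$ large,
$$
\int_{B_1}R\leq C\int_{B_{50}}\rho\,R ,
$$
where $C$ does not depend on the sequence.
\end{lem}
\begin{proof}
Let $(v,V)$ and $\mathcal E$ be as in Lemma \ref{section}. Since $V$ is bounded and $\int|dv-V|\leq C\,\mathcal E$, the local maximal function of $|dv|$ is bounded by $C$ on $B_4$ outside a set of measure $C\,\mathcal E$. By the Poincar\'e inequality, $v$ agrees outside this set with a bounded $C$-Lipschitz function $\tilde v$. Thus $\int_{B_4}|d\tilde v-V|^2\leq C\,\mathcal E$. Let $u$ be the harmonic function on $B_4$ with the boundary values of $\tilde v$. Then $|u|\leq C$ and
$$
\int_{B_4}|d(\tilde v-u)|^2=\int_{B_4}\langle d\tilde v-V,d(\tilde v-u)\rangle-\int_{B_4}(\tilde v-u)\,\dv V .
$$
It follows that $\int_{B_4}|\nabla u-V|^2\leq C\,\mathcal E$. By the Cheng--Yau estimate, $|\nabla u|\leq C$ on $B_3$.

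Let $\phi$ be a Lipschitz cutoff function supported in $B_3$ with $\phi=1$ on $B_2$. Since $u$ is harmonic, the vector field $\nabla_V\nabla u-\nabla_{\nabla u}V+(\dv V)\,\nabla u$ is divergence-free. Hence
$$
\Big|\int\nabla^2u(V,\nabla\phi^2)\Big|\leq C\int_{B_3}|\nabla V|\leq C\,\mathcal E .
$$
Bochner's formula now gives
$$
\int\phi^2\,\big(|\nabla^2u|^2+Ric(\nabla u,\nabla u)\big)=-\int\nabla^2u(\nabla u,\nabla\phi^2)\leq C\,\mathcal E+C\int\phi\,|\nabla^2u|\,|\nabla u-V| .
$$
By Young's inequality and \eqref{ricci pinching},
$$
\int_{B_2}\big(|\nabla^2u|^2+R\,|\nabla u|^2\big)\leq C\,\mathcal E .
$$
The function $f=\max\{1/2-|\nabla u|,0\}$ vanishes on a definite fraction of $B_2$, by the last assertion of Lemma \ref{section}. The Poincar\'e inequality and Proposition \ref{regularity} (iii) give $\int_{B_1}R\,f^2\leq C\int_{B_2}|\nabla f|^2\leq C\,\mathcal E$. Since $f+|\nabla u|\geq1/2$, the proof is complete.
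\end{proof}

\begin{lem}\label{decay}
There is $\lambda\in(0,1/1000)$ with the following property. If $M_i\to K$, then, along a subsequence, there are points $q_i$ converging to a point $q$ of the spine with $|q|\leq1/4$ such that
$$
\int_{B_{2\lambda}(q_i)}R\leq\lambda^{n-2}\int_{B_1}R .
$$
\end{lem}
\begin{proof}
We may assume that $a_i=\int_{B_1}R>0$. Passing to a subsequence, $R/a_i$ converges on the regular part of $B_1$ to a measure $\mu$ of mass at most $1$. We lift $\mu$ to $\RR^k\times(\RR^m\setminus\{0\})$. The limit of $S/a_i$ has the form $(\frac12\operatorname{Id}-T)\,\mu$, where $T\geq\varepsilon$ and $\operatorname{tr}T=1$. It is divergence-free off the spine by Proposition \ref{regularity} (v).

We test it with the vector field $\phi(z)\,\psi(|w|/t)\,w$, where $\phi,\psi\geq0$ are cutoff functions, $\psi$ is nonincreasing, and $\psi=1$ on $[0,1]$. This is allowed because the field is $O(|w|)$ and $\mu(\{0<|w|<s\})\to0$ as $s\to0$. The trace of $T$ over $\RR^m$ is at most $1-\varepsilon$. Hence $I(t)=\int\phi(z)\,\psi(|w|/t)\,d\mu$ satisfies
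$$
(m-2+2\,\varepsilon)\,I(t)\leq t\,I'(t)+C\,t\int|\nabla\phi|\,\psi(|w|/t)\,d\mu .
$$
If the last integral is $O(t^b)$, then integration gives $I(t)=O(t^{\min\{b+1,\,m-2+\varepsilon\}})$. We start with $b=0$ and repeat this $m$ times, shrinking the support of $\phi$ each time. This yields
$$
\mu(\{|z|\leq1/2,\ |w|\leq t\})\leq C\,t^{m-2+\varepsilon}.
$$
Given $\lambda$, there is therefore $q$ on the spine with $|q|\leq1/4$ and $\mu(\overline B_{100\lambda}(q))\leq C\,\lambda^{n-2+\varepsilon}$. We apply Lemma \ref{no concentration} at points $q_i\to q$ and at scale $2\,\lambda$. Since $\rho$ tends to zero at the spine, we obtain
$$
\limsup_{i\to\infty}\frac1{a_i}\int_{B_{2\lambda}(q_i)}R\leq C\,\mu(\overline B_{100\lambda}(q))\leq C\,\lambda^{n-2+\varepsilon}.
$$
It remains to choose $\lambda$ with $C\,\lambda^\varepsilon<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{no splitting}]
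Call a pair $(x,r)$ $\eta$-conical if $(M,r^{-2}g,x)$ is $\eta$-close to $(K,0)$. By Lemma \ref{decay}, there is a small $\eta>0$ such that, for every $\eta$-conical pair $(x,r)$, there is $x'\in B_{r/3}(x)$ for which $(x',\lambda\,r)$ is $\eta_0$-conical and
\begin{align}\label{iteration}
\int_{B_{2\lambda r}(x')}R\leq\lambda^{n-2}\int_{B_r(x)}R .
\end{align}
If $(x'',\lambda\,r)$ is $\eta$-conical for some $x''\in B_{\lambda r}(x')$, we repeat the step with this pair. The process stops after finitely many steps because $M$ is smooth.

We run the process from the base points of a sequence $M_i\to K$, starting at scale $1$. Let $M_i'$ be the rescaling at the last pair $(x',\lambda\,r)$. Each earlier pair $(x_j,r_j)$ satisfies $x'\in B_{r_j/2}(x_j)$ and, by \eqref{iteration},
$$
r_j^{2-n}\int_{B_{r_j}(x_j)}R\leq\int_{B_1}R .
$$
Together with Proposition \ref{regularity} (iv), this shows that $\int R\to0$ over every ball of fixed radius in $M_i'$. A subsequential limit of $M_i'$ therefore has flat regular set. It has $\AVR\geq\Theta$ by the Bishop--Gromov theorem. By Lemma \ref{isolated}, it is $K$, with base point within distance $1/2$ of the spine. For $i$ large, the process could thus have been continued. This is a contradiction.
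\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
A flat manifold of Euclidean volume growth is $\RR^n$, so we may assume that $(M,g)$ is not flat. Let $X$ be an asymptotic cone. Away from the vertex, the tangent cones of $X$ split off a line. By Propositions \ref{no splitting} and \ref{regularity}, $X$ is regular and flat there. Hence $X=\RR^n/\Gamma$, where $\Gamma$ acts freely on $S^{n-1}$ and has order $1/\AVR$. There are finitely many such cones and the set of asymptotic cones is connected, so $X$ is unique.

By Proposition \ref{regularity} (i), $S^{n-1}/\Gamma$ is diffeomorphic to the boundary of a compact domain in $M$. Its Euler characteristic is therefore even. If $n$ is odd, this Euler characteristic equals $2/|\Gamma|$. Thus $\AVR=1$, and $(M,g)$ is $\RR^n$ by the Bishop--Gromov theorem.
\end{proof}

\section{Proof of Theorem \ref{four}}
In this section, asymptotic estimates include the corresponding estimates for all derivatives. Let $G\cong\mathbb Z_2\times\mathbb Z_2$ be generated by the rotations by $\pi$ about the coordinate axes of $\RR^3$.

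\begin{lem}\label{base}
There are a complete length space $B$ homeomorphic to $\RR^3$ and points $p_1,p_2,p_3\in B$ with the following properties.
\begin{enumerate}[(i)]
\item $B^\circ=B\setminus\{p_1,p_2,p_3\}$ is a smooth Riemannian orbifold. Its singular set consists of three disjoint rays of cone angle $\pi$, one issuing from each $p_i$.
\item The sectional curvature of $B^\circ$ is nonnegative, and it is positive at some smooth point.
\item Outside compact sets, $B$ is isometric to $\RR^3/G$. The cyclic permutation of the coordinates extends to an isometric action of $\mathbb Z_3$ on $B$.
\item Near $p_i$, $B$ is the cone over an orbifold two-sphere $(Y,g_Y)$ with exactly one singular point, of angle $\pi$. Its curvature and area satisfy $K_Y\geq1$ and $|Y|\leq2\,\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B_+=\{|x_1|+|x_2|+|x_3|\geq1\}/G$. Its boundary consists of two flat equilateral triangles of side $\sqrt2$ with common edges. The dihedral angle of $B_+$ along these edges is $2\,\pi-\beta_0$, where $\beta_0=\arccos(-1/3)<\pi$ is the dihedral angle of the regular octahedron. We will fill in this boundary with a convex hypersurface of $\RR^4$.

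Let $\chi:\RR\to[0,\infty)$ be smooth, with $\chi=0$ on $[0,\infty)$, $\chi''>0$ on $(-\infty,0)$, and $\chi(-1)=1$. The set
$$
H=\{(y,t)\in\RR^3\times\RR:t^2+\chi(y_1)+\chi(y_2)+\chi(y_3)=1\}
$$
is a smooth convex hypersurface diffeomorphic to $\RR^3$. It is strictly convex where all $y_i<0$. Let $\Delta\subset\RR^2\times\{0\}\subset\RR^4$ be an equilateral triangle of side $\sqrt2$ centered at the origin, with vertices $v_1,v_2,v_3$ and height $l$. For $\mu>0$, let $H_\mu$ be the image of $H$ under the projective transformation
$$
(y,t)\mapsto\frac{(y_1\,v_1+y_2\,v_2+y_3\,v_3,\ \mu,\ \mu\,t)}{4+y_1+y_2+y_3}.
$$
The denominator is at least $1$ on $H$. Hence $H_\mu$ is a bounded smooth convex hypersurface, and its closure is $H_\mu\cup\Delta$. Its curvature is nonnegative and somewhere positive. Its intrinsic completion $B_-$ is a ball bounded by two copies of $\Delta$ with common edges.

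Where $y_i>0$, $H$ is invariant under translation in the $y_i$-direction. The corresponding part of $H_\mu$ is thus ruled by segments that end at $v_i$. Consequently, $H_\mu$ is a cone near each $v_i$, and it consists of two pieces of hyperplanes near the interior of $\Delta$. Near the interior of the edge $v_1v_2$, it is the product of an interval with the cone over the curve
$$
\{(l\,(y_3+4/3),\ \mu,\ \mu\,t):t^2+\chi(y_3)=1\}\subset\RR^3 .
$$
Hence $B_-$ is flat near the open faces and open edges of its boundary. Its dihedral angle $\beta(\mu)$ is the length of the radial projection of this curve to $S^2$. As $\mu\to0$, we have $\beta(\mu)\to0$. Both ends of the projected curve are at $(1,0,0)$, and its midpoint tends to $(0,1,0)$ as $\mu\to\infty$. Thus $\liminf_{\mu\to\infty}\beta(\mu)\geq\pi$, and we can choose $\mu$ with $\beta(\mu)=\beta_0$.

Glue $B_-$ to $B_+$ by a $\mathbb Z_3$-equivariant isometry of the boundaries. The total angle about each edge is $2\,\pi$, so the result $B$ is smooth and flat across the open faces and edges. Near the three vertices $p_i$, both pieces are cones, and hence so is $B$. The only singular point of the link $Y$ comes from the singular ray of $B_+$. We have $K_Y\geq1$ by (ii), and $|Y|\leq2\,\pi$ by volume comparison at the singular point.
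\end{proof}

For a function $f$ on a Riemannian manifold of dimension $d$, let $Lf=(d-2)\,\nabla^2f+(\Delta f)\,g$. For a constant $\tau$ and a convex function $\psi$, we have
\begin{align}\label{conformal}
Ric(e^{-2\tau f}g)\geq Ric(g)+\tau\,Lf-(d-2)\,\tau^2\,|df|^2\,g,\qquad L(\psi\circ\phi)\geq\psi'\,L\phi+\psi''\,|d\phi|^2\,g .
\end{align}

\begin{lem}\label{potential}
Let $c=3\,\pi/|Y|\geq3/2$. There are a metric $h$ on $B^\circ$ with $Ric_h\geq0$ and a positive $h$-harmonic function $V$ with the following properties.
\begin{enumerate}[(i)]
\item Near infinity, $h$ is the flat metric of $\RR^3/G$ and $V=9\,|x|^{-1}+O(|x|^{-4})$.
\item Near each $p_i$, we have $Ric_h>0$, $h=ds^2+P(s)\,g_Y$, and $dV=-c\,P^{-1}\,ds$. Here $P$ is smooth up to $s=0$, $P=s^2+O(s^3)$, and $P'''(0)<0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h_0$ be the metric from Lemma \ref{base}, and let $U$ be the set of smooth points where its Ricci curvature is positive. Choose a smooth function $\phi$ on $B^\circ$ that equals $1+\operatorname{dist}(\,\cdot\,,p_i)$ near $p_i$ and is negative near infinity. We may assume that it has finitely many critical points in $\{\phi\geq0\}$. By taking the transverse Hessian large, we arrange that $L\phi>0$ at those on the singular rays. We move the others into $U$ by a compactly supported diffeomorphism of the smooth part.

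Let $f=\psi\circ\phi$, where $\psi(t)=e^{\Lambda t-1/t}$ for $t>0$ and $\psi(t)=0$ otherwise. For $\Lambda$ large, \eqref{conformal} shows that $Lf$ dominates a positive multiple of $|df|^2\,h_0$ outside a compact subset of $U$. This property survives averaging $f$ over $\mathbb Z_3$. For small $\tau>0$, the metric $h=e^{-2\tau f}h_0$ then has $Ric_h\geq0$. Near $p_i$, $f$ is a smooth function of the distance with positive derivative at $0$. Hence $h$ has the form stated in (ii), and $Ric_h\geq\delta\,s^{-1}\,h$ there for some $\delta>0$.

Let $V_0(s)$ be a primitive of $-c/P$. It is harmonic near $p_i$, with flux $3\,\pi$. Cutting off these three functions and adding a correction of finite Dirichlet energy, we obtain a $\mathbb Z_3$-invariant harmonic function $V$ that tends to zero at infinity. It is positive by the maximum principle. Its lift to the end of $\RR^3$ has flux $36\,\pi$ and is invariant under the rotation group of a tetrahedron. This group has no invariant spherical harmonics of degree one or two. This gives (i).

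It remains to make $V$ radial near $p_i$. After adjusting the constant in $V_0$, separation of variables gives $V=V_0+v$ with $v=O(s^\nu)$ for some $\nu>0$. On the annulus $\{s_0\leq s\leq2\,s_0\}$, the closed form $*dv$ has no flux, so $*dv=d\sigma$ with $|\sigma|=O(s_0^\nu)$. Let $\zeta$ be a cutoff function that vanishes for $s\leq s_0$ and equals $1$ for $s\geq2\,s_0$. Put
$$
\tilde V=V_0+\zeta\,v\qquad\text{and}\qquad F=*dV_0+d(\zeta\,\sigma).
$$
Then $F$ is closed, and $F-*d\tilde V$ is supported in the annulus and of size $O(s_0^{1+\nu})\,|d\tilde V|$. The Hodge star on one-forms is given by the symmetric matrix $\sqrt{\det h}\,h^{-1}$, which determines $h$ in dimension three. Correcting this matrix linearly in the error, we obtain a metric $\tilde h=h+O(s_0^{1+\nu})$ that equals $h$ outside the annulus and satisfies $\tilde*\,d\tilde V=F$. The Ricci curvature changes by $O(s_0^{\nu-1})=o(s_0^{-1})$. For $s_0$ small, $\tilde h$ and $\tilde V$ have the required properties.
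\end{proof}

We need the following variant of the Gibbons--Hawking ansatz, which is the case $w(V)=V$.

\begin{lem}\label{ansatz}
Let $V$ be harmonic on an oriented three-manifold with metric $h$, and let $\theta$ be a connection form on a circle bundle with $d\theta=*dV$. Let $w=w(V)>0$ satisfy $w'=\sqrt{1+\lambda(V)\,w^2}$, where $\lambda\geq0$, and put $\kappa=\lambda'\,w/(2\,w')$. Then $g=w\,h+w^{-1}\,\theta^2$ has
\begin{align}\label{ricci formula}
Ric_g=Ric_h-\frac\lambda2\,dV^2-\frac\kappa2\,|dV|_h^2\,\big(h-w^{-2}\,\theta^2\big).
\end{align}
\end{lem}
\begin{proof}
Write $w=e^{-2u}$ and $Q=\frac12\,w^{-2}\,|dV|_h^2-\Delta_hu$. We use the formulas for the curvature of a circle bundle and for the conformal change from $h$ to $w\,h$. The mixed part of $Ric_g$ is a multiple of $*d(w^{-2}\,dV)=0$. The vertical part is $Q\,w^{-2}\,\theta^2$, and the horizontal part is
$$
Ric_h-2\,du^2+\tfrac12\,w^{-2}\,dV^2-Q\,h .
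$$
Since $V$ is harmonic, $2\,Q=w^{-2}\,(1-w'^2+w\,w'')\,|dV|_h^2=\kappa\,|dV|^2_h$. Also, $4\,du^2-w^{-2}\,dV^2=\lambda\,dV^2$.
\end{proof}

\begin{lem}\label{bolts}
There are a connected four-dimensional orbifold $N$ containing three disjoint copies of $Y$ and a metric $g$ on their complement with the following properties.
\begin{enumerate}[(i)]
\item $N$ has exactly three singular points, one on each copy of $Y$, and they are modeled on $\RR^4/\{\pm1\}$.
\item $Ric_g\geq0$, and $Ric_g>0$ at some point.
\item Outside a compact subset of $N$, $g$ is Ricci-flat and $g=g_0+O(r^{-6})$. Here $g_0$ is the flat cone metric over a space form $S^3/\Gamma$ with $|\Gamma|=72$, and $r$ is its radial coordinate.
\item Near each copy of $Y$, $N$ is a disc bundle over $Y$ and
\begin{align}\label{edge}
g=dt^2+a(t)^2\,\theta^2+b(t)^2\,g_Y .
\end{align}
Here $\theta$ has period $2\,\pi$, $d\theta=\pm c\,dA_Y$, $a$ is smooth and odd, $b$ is smooth, even, and positive, and $0<a'(0)<1$.
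\end{enumerate}
\end{lem}
\begin{proof}
Each singular ray of $B^\circ$, regarded as an oriented suborbifold of codimension two, determines an orbifold line bundle. The isotropy group along that ray acts by $-1$ on the fibers. The degree is $\pm1/2$ on a small sphere about the end point of the ray and $0$ on small spheres about the other two points. Take the tensor product of the third powers of these three bundles. Its circle bundle has smooth total space. The three spheres generate $H_2(B^\circ;\RR)$, and $V$ has flux $2\,\pi\cdot\frac32$ through each of them. With suitable orientations, there is therefore a connection form $\theta$ with $d\theta=*dV$. Near $p_i$, we may take $\theta$ to be pulled back from $Y$.

Fix $0<s_1<s_2$ so small that, for $s\leq s_2$, Lemma \ref{potential} (ii) applies and $P'''<0$. We also require that $V\geq V(s_2)$ only in these three regions. For small $m>0$, replace $P$ by $P_m=P-m^2\,\zeta$, where $\zeta=1$ for $s\leq s_1$ and $\zeta=0$ for $s\geq s_2$. Let $s_m=m+O(m^2)$ be the zero of $P_m$, and discard the region $s\leq s_m$. We keep $V$ for $s\geq s_2$ and continue it by $dV=-c\,P_m^{-1}\,ds$. Then $V$ is still harmonic and $d\theta=*dV$. Put
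$$
\lambda_0=P'(s_m)^2/c^2=O(m^2).
$$
Let $\lambda=\lambda_0\,\zeta$, viewed as a function of $V$. We take $\zeta$ nonincreasing in $s$, so $\lambda'\geq0$. Define $w$ and $g$ as in Lemma \ref{ansatz}, with $w=V$ for $V\leq V(s_2)$.

We check (ii) using \eqref{ricci formula}. Outside the regions $s\leq s_2$, we have $Ric_g=Ric_h\geq0$. For $s_1\leq s\leq s_2$, the horizontal part of $Ric_g$ is positive if $m$ is small. The vertical part is nonnegative, and it is positive where $\lambda'>0$. For $s_m<s\leq s_1$, we have $\kappa=0$ and
$$
Ric_g=\frac{P'^2-2\,P_m\,P''-\lambda_0\,c^2}{2\,P_m^2}\,ds^2+\Big(K_Y-\frac{P''}2\Big)\,g_Y .
$$
The numerator of the first coefficient vanishes at $s_m$ and has derivative $-2\,P_m\,P'''>0$. The second coefficient is positive because $P''<2$. This proves (ii).

For $s\leq s_1$, we have $w=\lambda_0^{-1/2}\sinh(\lambda_0^{1/2}\,(V-V_*))$, where the constant $V_*$ stays bounded as $m\to0$. By the choice of $\lambda_0$, the function $\lambda_0^{1/2}\,V+\log(s-s_m)$ is smooth up to $s_m$. Hence $(s-s_m)\,w$ is smooth and positive there. With $dt=w^{1/2}\,ds$, $a=w^{-1/2}$, and $b^2=w\,P_m$, the metric takes the form \eqref{edge}, and $a'(0)=\frac12\,\partial_s(w^{-1})(s_m)$. Put $s=m\,\sigma$ and let $m\to0$. Then $\lambda_0^{1/2}\,(V-V_*)+\log(\sigma-s_m/m)$ converges to $\log(\sigma+1)$, with derivatives, for bounded $\sigma$. Hence $(m\,w)^{-1}\to(\sigma^2-1)/(c\,\sigma)$ and
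$$
a'(0)\to1/c\leq2/3 .
$$
This gives (iv) for $m$ small. Adding the zero sections $\{t=0\}$ yields $N$. Over the singular point of $Y$, the isotropy group acts by $-1$ on both base and fiber, which gives (i).

Finally, the pullback of the bundle to the end of $\RR^3$ has degree $\pm18$. The Gibbons--Hawking metric with potential $9/|x|$ is flat $\RR^4/\mathbb Z_{18}$, with $r=6\,|x|^{1/2}$. In a $G$-invariant gauge, $\theta$ differs from the connection form of this model by $O(|x|^{-4})$. Thus $g=g_0+O(|x|^{-3})$. Dividing by $G$, which acts freely on the total space, we obtain (iii).
\end{proof}

\begin{lem}\label{smoothing}
Suppose that a metric on $N$ has the form described in Lemma \ref{bolts} (iv) near the three copies of $Y$ and that its Ricci curvature has a positive lower bound there. Then small neighborhoods of these copies can be replaced so as to obtain a smooth Riemannian manifold with $Ric>0$ on the modified part.
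\end{lem}
\begin{proof}
We first remove the cone angle. The Ricci tensor of \eqref{edge} is diagonal, with eigenvalues
$$
-\frac{a''}a-\frac{2\,b''}b,\qquad-\frac{a''}a-\frac{2\,a'\,b'}{a\,b}+\frac{c^2\,a^2}{2\,b^4},\qquad\frac{K_Y-b'^2}{b^2}-\frac{b''}b-\frac{a'\,b'}{a\,b}-\frac{c^2\,a^2}{2\,b^4}.
$$
We replace $a$ by $a(t)\exp\int_t^\infty\eta(s)\,s^{-1}\,ds$. Here $\eta$ has compact support in $(0,\delta)$, $0\leq\eta\leq\delta$, and $\int_0^\infty\eta\,s^{-1}\,ds=-\log a'(0)$. The result is a smooth orbifold metric. Up to errors $O(\delta)$, the third eigenvalue is unchanged and the first two increase by
\begin{align}\label{gain}
t^{-2}\,(\eta-\eta^2+t\,\eta').
\end{align}
Fix $\delta$ small. Choose $\eta_1:(0,\infty)\to[0,\delta/2]$ with the prescribed integral such that $\sqrt t\,\eta_1$ vanishes near $0$, is nondecreasing, and is eventually constant. Let $\eta$ be the product of $\eta_1(t/l)$, a fixed cutoff function equal to $1$ on $[0,\delta/2]$, and a normalizing constant. This constant tends to $1$ as $l\to0$. On $[0,\delta/2]$, \eqref{gain} is nonnegative because $t\,\eta'\geq-\eta/2$. On $[\delta/2,\delta]$, it tends to zero with $l$. Thus $Ric>0$ for $l$ small.

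We now resolve each singular point by an Eguchi--Hanson metric \cite{EH}; compare \cite{An2}. Let $r$ be the distance to the point. In normal coordinates, $g=g_0+O(r^2)$ with $g_0$ flat. Make a small conformal change $e^{-2\tau f}$, where $f$ has small support and $f=r$ near the point. By \eqref{conformal}, $Ric>0$ persists and $Ric\geq\tau/r$ near the point. Cutting off $g-g_0$ on an annulus $r_0\leq r\leq2\,r_0$ changes the Ricci curvature by $O(1)$ as $r_0\to0$. We may therefore assume that the metric is $e^{-2\tau r}g_0$ for $r\leq r_0<1/\tau$.

On $T^*S^2$, consider the Ricci-flat metric
$$
g_l=(1-l^4/r^4)^{-1}\,dr^2+r^2\,\big(\sigma_1^2+\sigma_2^2+(1-l^4/r^4)\,\sigma_3^2\big),\qquad r\geq l,
$$
where the $\sigma_j$ form a left-invariant orthonormal coframe of $S^3/\{\pm1\}$. For this metric, $r$ is smooth and convex, $|dr|\leq1$, and $\Delta r=3/r+l^4/r^5$. By \eqref{conformal}, $e^{-2\tau r}g_l$ has $Ric>0$ for $r\leq r_0$. As $l\to0$, $g_l\to g_0$ smoothly on $r_0/2\leq r\leq r_0$. For $l$ small, we can thus interpolate between the two metrics there and keep $Ric>0$.
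\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Let $(N,g)$ be as in Lemma \ref{bolts}, and let $U$ be a small ball on which $Ric_g>0$. Choose a positive smooth function $\phi$ with $\phi=1+t^2$ near the three copies of $Y$ and $\phi=r^{-5}$ near infinity. The eigenvalues of $L\phi$ tend to $8,8,4,4$ as $t\to0$. Those of $r^7L\phi$ tend to $75,5,5,5$ as $r\to\infty$. We may assume that $\phi$ has finitely many other critical points and, after applying a diffeomorphism, that they lie in $U$.

Let $f=\psi\circ\phi$, where $\psi$ is convex and $\psi(s)=s$ for small $s$. We take $\psi''/\psi'$ large on the range of $\phi$ over the compact set where $L\phi$ is not positive. By \eqref{conformal}, $Lf>0$ outside a compact subset of $U$. For small $\tau>0$, the Ricci curvature of $e^{-2\tau f}g$ therefore has a positive lower bound on each bounded set. Near infinity,
$$
Ric\geq\tau\,r^{-7}\qquad\text{and}\qquad|Rm|=O(r^{-7}).
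$$
The conformal change preserves the form \eqref{edge} and the value of $a'(0)$. Lemma \ref{smoothing} now gives a smooth complete manifold $M$ with $Ric>0$ and the same end. It satisfies \eqref{pinching} near infinity by the last display, and hence everywhere. Its asymptotic volume ratio is $1/72$.

For the second metric, cut off $g-g_0$ on a distant annulus $r_1\leq r\leq2\,r_1$. This changes the Ricci curvature by $O(r_1^{-8})$, so $Ric>0$ is preserved, and the metric is $e^{-2\tau r^{-5}}g_0$ for $r\geq2\,r_1$. Replace $r^{-5}$ by $\psi_1(r^{-5})$ there, where $\psi_1$ is convex, constant near $0$, and equal to the identity on $[(3\,r_1)^{-5},\infty)$. By \eqref{conformal}, $Ric\geq0$. The new metric is flat near infinity and has $Ric>0$ on an open set.
\end{proof}

\appendix
\section{The harmonic radius}\label{appendix}
Here we prove Proposition \ref{regularity}, under the assumptions of Section \ref{section odd}.

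In harmonic coordinates $x^a$, Bochner's formula reads
\begin{align}\label{bochner}
\Delta g^{ab}=2\,Ric^{ab}+2\,\langle\nabla^2x^a,\nabla^2x^b\rangle,
\end{align}
and $\Delta=g^{cd}\,\partial_c\partial_d$. Suppose that $g$ is uniformly close to the Euclidean metric. The trace of the right side of \eqref{bochner} is then comparable to $R+|\partial g|^2$, and it bounds every component. Let $\bar g$ be a constant metric close to $g$. We test the trace with a cutoff function, and we test \eqref{bochner} with a cutoff function times $g^{ab}-\bar g^{ab}$. For concentric coordinate balls, this gives
\begin{align}\label{caccioppoli}
\int_{\BB_{2s}}R\leq\frac C{s^2}\int_{\BB_{4s}}|g-\bar g|,\qquad\int_{\BB_s}|\partial g|^2\leq\frac C{s^2}\,\sup_{\BB_{4s}}|g-\bar g|\int_{\BB_{4s}}|g-\bar g| .
\end{align}

We use the Bianchi identity in the form of L.~Landau and E.~Lifshitz \cite[\S96]{LL}. Let $\mathfrak g^{ab}=\sqrt{\det g}\,g^{ab}$, so that $\partial_a\mathfrak g^{ab}=0$, and let
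$$
T^{ab}=-\tfrac12\,\partial_c\partial_d\big(\mathfrak g^{ab}\,\mathfrak g^{cd}-\mathfrak g^{ac}\,\mathfrak g^{bd}\big)=-\tfrac12\,\mathfrak g^{cd}\,\partial_c\partial_d\mathfrak g^{ab}+\tfrac12\,\partial_d\mathfrak g^{ac}\,\partial_c\mathfrak g^{bd}.
$$
The expression in parentheses is antisymmetric in $b$ and $c$. Together with \eqref{bochner}, this shows that
\begin{align}\label{landau}
\partial_bT^{ab}=0\qquad\text{and}\qquad|T^{ab}-(\det g)\,S^{ab}|\leq C\,|\partial g|^2 .
\end{align}

\begin{lem}\label{morrey}
If $\delta_0$ is small, then, in every chart of radius $1$,
$$
\int_{\BB_s(y)}R\leq C\,s^{n-2+2\alpha}\quad\text{for }y\in\BB_{3/4}\text{ and }s\leq1/16,\qquad\|g_{ab}\|_{C^{2\alpha}(\BB_{1/2})}\leq C .
$$
\end{lem}
\begin{proof}
Let $I(s)$ and $J(s)$ be the Euclidean integrals of $R$ and $|\partial g|^2$ over $\BB_s(y)$. By \eqref{caccioppoli}, $I(1/16)\leq C$ and $J(s)\leq C\,s^{n-2+2\alpha}$. By \eqref{landau},
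$$
\int_{\BB_s(y)}\operatorname{tr}T=s\int_{\partial\BB_s(y)}T(\nu,\nu).
$$
We have $\operatorname{tr}_gS=\frac{n-2}2\,R$ and $S\leq(\frac12-\varepsilon)\,R\,g$. Since $(n-2)/(1-2\,\varepsilon)>n-2+\varepsilon$, it follows for small $\delta_0$ that
$$
(n-2+\varepsilon)\,I\leq s\,I'+C\,(J+s\,J').
$$
Multiply by $s^{1-n-\varepsilon}$ and integrate from $s$ to $1/16$. As $2\,\alpha<\varepsilon$, this gives $I(s)\leq C\,s^{n-2+2\alpha}$. By \eqref{bochner}, the same bound holds for the integral of $|\Delta g^{ab}|$. The H\"older estimate now follows from the standard bounds for the Green function and its gradient for divergence form operators with $C^\alpha$ coefficients.
\end{proof}

\begin{lem}\label{anderson}
There is $\eta>0$ such that $|B_r(x)|\geq(1-\eta)\,\omega_n\,r^n$ implies $\rho(x)\geq\eta\,r$.
\end{lem}
\begin{proof}
We follow \cite{An}. If the lemma fails, point selection gives rescalings with $\rho=1$ at the base point, with $\rho\geq1/2$ on balls whose radii tend to infinity, and with volume ratios of these balls tending to $1$. By \cite{CC1}, they converge to $\RR^n$, and there are uniformly bounded harmonic maps $u:B_{10}\to\RR^n$ with $\langle\nabla u^a,\nabla u^b\rangle\to\delta^{ab}$ in $L^1$. By Lemma \ref{morrey} and Schauder estimates, these inner products are bounded in $C^{2\alpha}(B_5)$. They therefore converge in $C^\alpha$. The local inverse of $u$ at the base point extends to a Euclidean ball of radius $2$ and is a chart. This contradicts $\rho=1$.
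\end{proof}

\begin{lem}\label{coordinates}
In a chart of radius $1$, let $a=\int_{\BB_{3/4}}R$. There are harmonic functions $u^1,\dots,u^n$, bounded by $C$ in $C^{2,\alpha}(\BB_{1/2})$, such that
$$
\int_{\BB_{1/2}}|\langle\nabla u^j,\nabla u^k\rangle-\delta^{jk}|\leq C\,a .
$$
\end{lem}
\begin{proof}
By \eqref{gauge}, there is an orthonormal coframe $V^j$ on $\BB_{3/4}$ with $\int|\nabla V^j|\leq C\,a$. The averaged homotopy operator in the Poincar\'e lemma has a kernel bounded by $C\,|x-y|^{1-n}$; see \cite{IL}. Hence $V^j=dy^j+\xi^j$ with $\|\xi^j\|_{L^p}\leq C\,a$, where $p=1+1/n$. Solve $\Delta v^j=\dv V^j-\dv\xi^j$ with zero boundary values. Since $L^1\subset W^{-1,p}$, the $L^p$ estimate gives $\|dv^j\|_{L^p}\leq C\,a$. Then $u^j=y^j-v^j$ is harmonic and $\|du^j-V^j\|_{L^p}\leq C\,a$. We subtract the mean value and apply interior estimates.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regularity}]
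If $\rho$ were infinite at some point, Lemma \ref{morrey} and scaling would give $R\equiv0$, and $(M,g)$ would be flat. Indeed, the metrics in arbitrarily large charts converge locally uniformly to a constant metric, so that small and large balls about that point all have Euclidean volume. Restricting charts to smaller balls shows that $\rho$ is $2$-Lipschitz. Assertion (i) follows from volume convergence and Lemmas \ref{morrey} and \ref{anderson}.

To prove (v), apply Lemma \ref{coordinates} near a regular point, where $a\to0$. By interpolation, $\langle\nabla u^j,\nabla u^k\rangle\to\delta^{jk}$ uniformly. Hence the limit is flat, and the $u^j$ are harmonic coordinates that converge to flat coordinates. In these coordinates, \eqref{caccioppoli} gives $\int|\partial g|^2=o(a)$ on a smaller ball. The second part of (v) now follows from \eqref{landau}.

Next, we prove (iv) over compact subsets of the regular set. If $X$ splits off a line, there are harmonic functions $u_i$ with $f_i=|\nabla u_i|^2-1\to0$ in $L^1$ on bounded sets. If $X$ is a cone with radial coordinate $d$, there are functions $u_i\to d^2/2$ on annuli with $\Delta u_i=n$ and $f_i=|\nabla u_i|^2-2\,u_i\to0$ in $L^1$. Both facts are from \cite{CC1}. In either case, $\Delta f_i\geq2\,\varepsilon\,R\,|\nabla u_i|^2$. We integrate against a cutoff function in a chart. By Schauder estimates, $f_i\to0$ uniformly there, so $|\nabla u_i|$ is bounded below. Hence $\int R\to0$ in the chart.

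For (ii), we adapt the proof of \cite[Theorem 5.2]{CN2}. Since noncollapsed limits have no boundary \cite{CC2}, it suffices to exclude $M_i\to\RR^{n-2}\times Z_0$, where $Z_0$ is the cone over a circle of length less than $2\,\pi$. We use the slicing theorem \cite[Theorem 1.23]{CN2}, which requires only a lower Ricci bound. It provides harmonic maps $u_i:B_2\to\RR^{n-2}$ converging to the projection, values $s_i\to0$, and numbers $\delta_i\to0$ with the following property. For all $x\in u_i^{-1}(s_i)\cap B_1$ and $r\leq1$, a linear transform of $u_i$ is a $\delta_i$-splitting map on $B_r(x)$.

Let $x_i$ minimize $\rho$ on $u_i^{-1}(s_i)\cap\overline B_{1/2}$. By the implicit function theorem, these level sets come arbitrarily close to the vertex. By (i), $x_i$ converges to the vertex and $\rho(x_i)\to0$. Rescale so that $\rho(x_i)=1$. A subsequence converges to a space $\RR^{n-2}\times Z$, and suitable linear transforms of $u_i-s_i$ converge to the projection. The points of $\{0\}\times Z$ that are limits of points of the level sets are regular. They form a nonempty closed set, which is also open by the implicit function theorem. Hence $\RR^{n-2}\times Z$ is regular everywhere, and it is flat by the two preceding paragraphs. It has Euclidean volume growth, so it is $\RR^n$. By Lemma \ref{anderson}, this contradicts $\rho(x_i)=1$.

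We turn to (iii). By (i), (ii), and compactness, there is $\eta>0$ such that $\rho(y)\geq\eta\,t$ whenever $B_t(y)$ is $\eta\,t$-close to a ball about the vertex of a cone that splits off $\RR^{n-2}$. By quantitative stratification \cite[Theorem 1.3]{CN1}, the points $y\in B_r(x)$ for which this closeness fails for all $t\in[s,r]$ have volume at most $C\,(s/r)^{3-\eta}\,r^n$. Therefore,
\begin{align}\label{stratification}
|B_r(x)\cap\{\rho<s\}|\leq C\,s^{5/2}\,r^{n-5/2}.
\end{align}
Cover $M$ by balls of radius $\rho/100$ with bounded overlap. By Lemma \ref{morrey}, the integral of $R$ over each of them is at most $C$ times that of $\rho^{-2}$. Hence \eqref{stratification} gives
$$
\int_{B_r(x)\cap\{\rho<s\}}R\leq C\,s^{1/2}\,r^{n-5/2}\qquad\text{for }s\leq r.
$$
This completes the proof of (iv). With Lemma \ref{morrey}, it also gives the first inequality in (iii). In the same way,
$$
r^{2-n}\int_{B_r(x)}R\,\rho^{-1/4}\leq C\,\rho(x)^{-1/4}\,\min\big\{(r/\rho(x))^{2\alpha},\,(\rho(x)/r)^{1/4}\big\}.
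$$
The Green function of $M$ satisfies $G(x,y)\leq C\operatorname{dist}(x,y)^{2-n}$ by \cite{LY}. Summing over dyadic radii, we see that the positive function $\varphi=\int G(\,\cdot\,,y)\,R\,\rho^{-1/4}\,dy$ is at most $C\,\rho^{-1/4}$. Thus $-\Delta\varphi\geq c\,R\,\varphi$. Multiplying by $f^2/\varphi$ and integrating by parts gives the second inequality in (iii).
\end{proof}

\end{document}
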